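\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem*{ntheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\id{\mathrm{id}}
\newcommand\op{\mathrm{op}}
\newcommand\ol{\overline}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\nr{nr}
\DeclareMathOperator\re{Re}

\title{Connes embeddability of universal quantum groups beyond the Kac case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the von Neumann algebras of all free unitary and free orthogonal quantum groups are QWEP, i.e.\ embed with expectation into ultraproducts of matrix algebras. In dimension at least three this was known for quantum groups of Kac type, by way of finite-dimensional representations. In the remaining cases such representations do not separate the Hopf algebra.

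We also prove that every von Neumann algebra on which a free orthogonal quantum group acts ergodically is QWEP. Both results come from a variational construction of biunitary matrices in the ultrapower of a free Araki--Woods factor.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the approximation of quantum group algebras by matrices. The basic examples are the universal Hopf $*$-algebras of Van Daele and Wang \cite{VDW}: the free unitary algebras $A_u(Q)$ and the free orthogonal algebras $B_u(F)$, where $Q$ and $F$ are $n\times n$ matrices. Every compact matrix quantum group embeds in the one underlying some $A_u(Q)$, so that these algebras play the part of group algebras of free groups.

For scalar $Q$ and $F$ the picture is well understood. Chirvasitu \cite{Chi15} proved that the algebras are separated by their finite-dimensional $*$-representations, and Brannan, Collins and Vergnioux \cite{BCV} proved that their von Neumann algebras have the Connes embedding property. Both papers exclude $n=3$, which was settled in \cite{Chi20}. Similar results hold for quantum permutation groups \cite{BCF} and for tracial quantum automorphism groups \cite{BEHY}.

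All of this concerns quantum groups of \emph{Kac type}, whose Haar state is a trace. The restriction is forced: by a theorem of So\l tan \cite{Sol}, finite-dimensional $*$-representations cannot separate $A_u(Q)$ when $Q$ is not scalar. The embedding problem nevertheless keeps its meaning. For non-scalar $Q$ the von Neumann algebra of $A_u(Q)$ is a factor of type III \cite{DFY}, and the appropriate form of Connes embeddability is Kirchberg's property \emph{QWEP} \cite{Kir}. By \cite{AHW}, it amounts to embedding with a conditional expectation into an ultraproduct of matrix algebras carrying states that need not be tracial. Since \cite{MIP} we know that not every factor has this property.

For $n=2$ the answer is positive, because $B_u(F)$ is then the function algebra of $SU_q(2)$ and the von Neumann algebra of $A_u(Q)$ is a free Araki--Woods factor \cite{Ban97,DFY}. To our knowledge the problem was open in the non-Kac case for every $n\ge3$. The proofs in the Kac case approach the Haar state by convolving simpler traces. This has no evident substitute, since convolution preserves traciality but not the KMS condition. Our main result (Theorem~\ref{th.main}) settles all cases.

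\begin{ntheorem}
For all $Q$ and $F$, the von Neumann algebras of $A_u(Q)$ and $B_u(F)$ are QWEP.
\end{ntheorem}

The method does not start from a known representation, and so it applies to quantum homogeneous spaces as well (Theorem~\ref{th.erg}).

\begin{ntheorem}
Every von Neumann algebra admitting an ergodic action of a free orthogonal quantum group is QWEP.
\end{ntheorem}

The defining relations of $A_u(Q)$ say that a matrix is \emph{biunitary}. We show that they can be solved, to any accuracy, by equivariant polynomials in free generalized circular elements. To find the polynomials we maximize the logarithm of the Fuglede--Kadison determinant minus a quadratic term. A maximizer is stable under perturbation by a free circular element, and this bounds a certain operator $\Theta$. The whole problem depends only on the quantum dimension $\delta$, so we may study it for $2\times2$ matrices, as in $SU_q(2)$. There an energy estimate shows that a stable critical point is biunitary as soon as $\delta\ge3$. We do not know whether this last statement holds for $2<\delta<3$. That range is not needed for the two theorems above.

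Several ingredients have a history. Biunitary connections on graphs are due to Ocneanu \cite{Ocn}. The weighted graphs we use are those of De Commer and Yamashita \cite{DY2}, and our Gaussian model is a two-coloured version of that of Guionnet, Jones and Shlyakhtenko \cite{GJS}. At an exact solution $\Theta$ is a version of Vergnioux's edge-reversing operator \cite{Ver}, which was related to the derivative of the defining relations in \cite{BV}. Finally, Brannan and Kirkpatrick \cite{BK} obtained an approximation in the opposite direction, of generalized circular elements by generators of $B_u(F)$ as the quantum dimension grows.

Section~\ref{se.prel} gathers the background and sets up the diagram calculus. In Section~\ref{se.main} we reduce the main theorem to an existence result for connections, prove that result, and then turn to quantum automorphism groups and ergodic actions.

\section{Preliminaries}\label{se.prel}

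States on von Neumann algebras are normal and faithful unless they are used to compute numerical ranges. We fix a free ultrafilter $\omega$ on the positive integers. The numerical radius of an operator $S$ is denoted by $\nr(S)$.

\subsection{Universal quantum groups}\label{ss.qg}

Let $n\ge2$. For a positive invertible $Q\in M_n(\bC)$, the $*$-algebra $A_u(Q)$ is universal for a matrix $v=(v_{ij})$ such that $v$ and $Q^{1/2}\ol vQ^{-1/2}$ are unitary, where $\ol v=(v_{ij}^*)$. We may take $Q$ diagonal and scale it so that
\[
\delta:=\Tr Q=\Tr Q^{-1}.
\]
Then $\delta\ge n$. For $F$ with $F\ol F=\pm1$, the algebra $B_u(F)$ is the quotient of $A_u(F^*F)$ by the relation $v=F\ol vF^{-1}$.

For any of these Hopf $*$-algebras $A$, we write $L(A)$ for the weak closure in the GNS representation of the Haar state $h$. If $W$ is a unitary corepresentation, $(\id\otimes h)(W)$ is the orthogonal projection onto its fixed vectors. By \cite{Ban97}, the Hopf subalgebras of $A_u(F^*F)$ and $B_u(F)$ generated by the elements $v_{ij}^*v_{kl}$ are isomorphic. The second one is the fixed point algebra of the automorphism $v\mapsto-v$.

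\subsection{QWEP and ultrapowers}\label{ss.qwep}

A von Neumann algebra is QWEP if it is a quotient of a $C^*$-algebra with the weak expectation property. We use only the following facts. Injective algebras are QWEP. The property passes to direct sums, corners, tensor products with $B(H)$ and ranges of conditional expectations \cite{Oza}, and to Ocneanu ultrapowers \cite{AHW}. Free Araki--Woods factors are QWEP \cite{PS,Nou}.

\begin{lemma}\label{le.Z2}
If $\bZ/2$ acts on $N$ and the fixed point algebra $N_0$ is QWEP, then so is $N$.
\end{lemma}
\begin{proof}
The two minimal projections $p_\pm$ of the group algebra add up to $1$ in $N\rtimes\bZ/2$, and both corners are isomorphic to $N_0$. The central support of $p_+$ therefore splits the crossed product into an algebra stably isomorphic to $N_0$ and a direct summand of $N_0$. Finally, $N$ is the range of an expectation on $N\rtimes\bZ/2$.
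\end{proof}

An element $y$ of $(N,\varphi)$ is \emph{homogeneous of weight} $\lambda>0$ if $\varphi(yy')=\lambda\varphi(y'y)$ for all $y'$. These are the eigenvectors of the modular group, and $\varphi(y)=0$ unless $\lambda=1$. A bounded sequence of elements of weight $\lambda$ defines an element of weight $\lambda$ in the Ocneanu ultrapower $N^\omega$ \cite{AH}, whose state we again call $\varphi$. By Takesaki's theorem, a von Neumann subalgebra generated by homogeneous elements is the range of a state-preserving expectation.

\subsection{Weighted graphs and connections}\label{ss.graphs}

Fix $\delta>2$ and write $\delta=q+q^{-1}$ with $0<q<1$.

\begin{definition}
A \emph{$\delta$-graph} is a countable directed graph with a fixed-point-free involution $e\mapsto\ol e$ reversing the edges, and with weights $w(e)>0$, such that $w(e)w(\ol e)=1$ and the weights of the edges leaving any vertex add up to $\delta$.
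\end{definition}

Weights lie in $[\delta^{-1},\delta]$, so the graph is locally finite. Paths are read from left to right, and those of length zero are the vertices. We extend $w$ multiplicatively to paths, and $\ol e$ denotes the reversed path.

\begin{example}\label{ex.q}
The graph $\Lambda_q$ has one vertex and two edges $+$ and $-$, exchanged by the involution, with $w(+)=q$ and $w(-)=q^{-1}$.
\end{example}

Now fix two $\delta$-graphs, called \emph{black} and \emph{red}. A \emph{$(k,l)$-tensor} over a $*$-algebra is a family $Y=(Y_{ef})$ of its elements, indexed by a black path $e$ of length $k$ and a red path $f$ of length $l$. We say that $Y$ has $k$ black and $l$ red legs. Products and adjoints are defined by
\[
(YY')_{ee',ff'}=Y_{ef}Y'_{e'f'},\qquad (Y^\sharp)_{ef}=(Y_{\ol e\,\ol f})^*.
\]
In either colour and at any position we can apply a \emph{cap} or a \emph{cup}:
\[
(\cap Y)_{\cdots}=\sum_e w(e)^{1/2}Y_{\cdots e\ol e\cdots},\qquad
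(\cup Y)_{\cdots ee'\cdots}=[e'=\ol e]\,w(e)^{1/2}Y_{\cdots}.
\]
Here $[\,\cdot\,]$ is $1$ or $0$ according to whether the condition holds. These operations satisfy the zigzag identities and $\cap\cup=\delta$. Hence Temperley--Lieb diagrams act on the legs of each colour. Cups alone produce the vectors attached to non-crossing pairings, which are linearly independent because $\delta>2$.

A $(1,1)$-tensor $t$ is called a \emph{letter}. For a black vertex $p$ and a red vertex $r$ we form the finite matrix
\begin{equation}\label{eq.M}
M(t)_{fe}=\bigl(w(e)/w(f)\bigr)^{1/4}\,t_{ef},\qquad e\text{ starting at }p,\quad f\text{ ending at }r .
\end{equation}
We regard $M(t)$ as the direct sum of these blocks. In the same way, a $(2,0)$-tensor $Y$ is regarded as the \emph{black matrix} with entries $(w(e)w(e'))^{1/4}Y_{\ol ee'}$, and a $(0,2)$-tensor as the \emph{red matrix} with entries $(w(f)w(f'))^{-1/4}Y_{f\ol{f'}}$. With these normalizations cups are identity matrices, and matrix multiplication is multiplication of tensors followed by a cap. In particular $M(t)^*M(t')$ is $t^\sharp t'$ with its red legs capped, and $M(t)M(t')^*$ is $tt'^\sharp$ with its black legs capped.

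\begin{definition}
A \emph{connection} is a letter $u=u^\sharp$ such that $M(u)$ is unitary.
\end{definition}

Equivalently, $u=u^\sharp$ and capping $uu$ in either colour gives the cup of the other colour. Let $u^{(k)}$ be the matrix obtained by applying \eqref{eq.M} to the $(k,k)$-tensor $u^k$. For a connection these matrices are unitary, and they intertwine the black and the red action of every Temperley--Lieb diagram.

\subsection{Gaussian tensors}\label{ss.gauss}

Consider the full Fock space with creation operators $\ell^m_{ef}$, for $m\ge1$ and edges $e,f$ of the two graphs. The formula
\[
\sigma^m_{ef}=(w(e)w(f))^{-1/4}\,\ell^m_{ef}+(w(e)w(f))^{1/4}\,(\ell^m_{\ol e\,\ol f})^*
\]
defines self-adjoint letters $\sigma^m$. Their entries generate a free Araki--Woods factor $\Gamma$ with faithful vacuum state $\varphi$, and $\sigma^m_{ef}$ has weight $w(e)w(f)$ \cite{Shl}. Let $E$ denote the entrywise application of $\varphi$. The free Wick formula reads
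\begin{equation}\label{eq.wick}
E(\sigma^{m_1}\cdots\sigma^{m_k})=\sum_\pi \pi\otimes\pi ,
\end{equation}
where $\pi$ runs over the non-crossing pairings that join only equal superscripts, and is drawn once in each colour.

A \emph{diagram polynomial} is a formal linear combination of words in the $\sigma^m$, each acted on by a black and a red Temperley--Lieb diagram. It can be evaluated on any pair of $\delta$-graphs, and its $(e,f)$ entry has weight $w(e)w(f)$. By \eqref{eq.wick}, its expectation is a linear combination of pairs of non-crossing pairings, with coefficients that do not depend on the graphs.

\begin{definition}
A tensor over $\Gamma^\omega$ is \emph{Gaussian} if it is represented by a sequence of diagram polynomials in which each entry stays bounded.
\end{definition}

Gaussian tensors are closed under all of the operations above. Their entries are homogeneous, and their expectations are again combinations of pairs of non-crossing pairings. In particular, $E(Y)=0$ if $Y$ has an odd number of legs of some colour.

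We record computations of $E$ in \emph{abstract index notation}. Black legs are labelled $i,j,k$ and red legs $\mu,\nu,\rho$. A repeated label stands for a string joining two legs, a closed string contributes $\delta$, the symbol $t^*_{i\mu}$ stands for $t^\sharp$, and $\tau$ stands for $E$. This is what one would write for $\delta\times\delta$ matrices over a tracial algebra. It is legitimate for every $\delta$, since \eqref{eq.wick} computes $E$ by following strings and counting loops. As rotations permute the non-crossing pairings, $\tau$ is invariant under cyclic permutations of its argument. Actual entries will always carry the indices $e,f$ or $\pm$.

For Gaussian letters put $\la t,t'\ra=\tau(t_{i\mu}t'^*_{i\mu})$ and $\|t\|_2^2=\la t,t\ra$. Two points have only one pairing, so
\begin{equation}\label{eq.schur}
\tau(t_{i\mu}t'^*_{j\nu})=\delta^{-2}\la t,t'\ra\,[i=j][\mu=\nu].
\end{equation}
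In terms of entries this gives
\begin{equation}\label{eq.entries}
\varphi(t_{ef}^*t_{ef})=\frac{\|t\|_2^2}{\delta^2}(w(e)w(f))^{-1/2},\qquad
\varphi(t_{ef}t_{ef}^*)=\frac{\|t\|_2^2}{\delta^2}(w(e)w(f))^{1/2}.
\end{equation}
For a black matrix put $\Tr Y=\tau(Y_{ii})$, and similarly for a red one. This functional is tracial, $\Tr1=\delta$, and $\la t,t'\ra=\Tr(M(t')^*M(t))$. Every diagonal entry of $Y$ has expectation $\delta^{-1}\Tr Y$. Hence $\Tr$ is positive and faithful, and every block of $M(t)$ has norm
\begin{equation}\label{eq.norm}
\|M(t)\|=\lim_{k\to\infty}\Tr\bigl((M(t)^*M(t))^k\bigr)^{1/2k}.
\end{equation}
The matrices $M(t)^*M(t)$ and $M(t)M(t)^*$ have the same distribution, and therefore the same spectrum. Polynomial approximation shows that Gaussian tensors are closed under continuous functional calculus.

Finally, let $u$ be a Gaussian letter represented by $(p_m)$. A \emph{fresh circular letter} $s$ is one represented by $(\sigma^{r_m}+\sqrt{-1}\,\sigma^{r_m+1})/\sqrt2$, where $r_m$ exceeds all superscripts occurring in $p_m$. Say that a tensor is \emph{built from} $u$ if it is obtained from $u$ by the operations above and functional calculus. For such tensors $L,L',R,R'$, formula \eqref{eq.wick} gives
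\begin{equation}\label{eq.free}
\tau(L\,s_{i\mu}\,RR'\,s^*_{j\nu}\,L')=[i=j][\mu=\nu]\,\tau(L'L)\,\tau(RR').
\end{equation}
The analogous expression with $s$ in both places, or $s^*$ in both, vanishes.

\section{Universal quantum group von Neumann algebras are QWEP}\label{se.main}

Here is the precise form of the main result.

\begin{theorem}\label{th.main}
The algebras $L(A_u(Q))$ and $L(B_u(F))$ are QWEP for all $Q$ and $F$. For $n\ge3$ there is a state-preserving embedding, with expectation, of $L(A_u(Q))$ into the ultrapower of a free Araki--Woods factor.
\end{theorem}

We deduce it from a statement that does not mention quantum groups.

\begin{theorem}\label{th.conn}
If $\delta\ge3$, every pair of $\delta$-graphs carries a Gaussian connection.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th.main}, assuming Theorem~\ref{th.conn}]
By \S\ref{ss.qg} and Lemma~\ref{le.Z2} it suffices to treat $A_u(Q)$. For $n=2$ its von Neumann algebra is a free Araki--Woods factor \cite{Ban97,DFY}. So let $n\ge3$, whence $\delta\ge3$.

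For both graphs take two vertices $0,1$, with $n$ edges from $0$ to $1$ weighted by the eigenvalues of $Q$, together with their reverses. Let $u$ be a Gaussian connection, and let $V$ be the block of $M(u)$ indexed by the edges from $0$ to $1$. The block indexed by their reverses is $Q^{1/2}\ol VQ^{-1/2}$. Both are unitary, so $v\mapsto V$ defines a $*$-homomorphism $\theta:A_u(Q)\to\Gamma^\omega$.

We claim that $\varphi\circ\theta=h$. Let $W$ be any tensor product of copies of $v^+=v$ and $v^-=Q^{1/2}\ol vQ^{-1/2}$. Let $\Pi$ be the projection onto its fixed vectors, and put $P=(\id\otimes\varphi\theta)(W)$. Since $W$ is unitary we have $\Pi W=\Pi$, so $\Pi P=\Pi$.

On the other hand, $P$ is a limit of matrices of moments of entries of diagram polynomials. The Wick formula holds for arbitrary products of entries of the $\sigma^m$, whether or not their indices form paths. It shows that every column of such a matrix is a combination of vectors made from red cups and caps. The two cups are fixed vectors of $v^+\otimes v^-$ and $v^-\otimes v^+$, so these columns are fixed by $W$. Thus $P=\Pi P=\Pi$, which proves the claim.

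It follows that $\theta$ extends to a state-preserving embedding of $L(A_u(Q))$. Its image is generated by homogeneous elements, and so is the range of an expectation. We conclude by \S\ref{ss.qwep}.
\end{proof}

Theorem~\ref{th.conn} can in turn be reduced to a single case. A sequence of self-adjoint diagram polynomials $p_m$ represents a connection exactly when the matrices $M_m=M(p_m)$ are bounded and
\[
\lim_\omega\Tr\bigl((M_m^*M_m-1)^2\bigr)=\lim_\omega\Tr\bigl((M_mM_m^*-1)^2\bigr)=0 .
\]
By \eqref{eq.wick} and \eqref{eq.norm}, these conditions do not depend on the graphs. \emph{Until the end of \S\ref{ss.energy} we therefore take both graphs to be the graph $\Lambda_q$ of Example~\ref{ex.q}.} All tensors will be Gaussian.

\subsection{A variational problem}\label{ss.var}

For a self-adjoint letter $u$ and $\eta\ge0$ write $U=M(u)$, and set
\[
\Phi_\eta(u)=\Tr\log(U^*U+\eta)-\|u\|_2^2 .
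\]
When $\eta=0$ we only allow those $u$ for which $U$ is invertible. Put
\[
A=(U^*U+\eta)^{-1},\qquad B=(UU^*+\eta)^{-1},\qquad X=UA,
\]
and let $x$ be the letter with $M(x)=X$. Define mutually adjoint operators on letters by
\[
(\Theta c)_{j\mu}=x_{i\mu}\,c_{i\nu}\,x_{j\nu},\qquad
(\Theta^\dagger c)_{i\nu}=x^*_{i\mu}\,c_{j\mu}\,x^*_{j\nu}.
\]
Let $c$ be a self-adjoint letter and $C=M(c)$. Expanding the logarithm and using $1-UAU^*=\eta B$, we get
\begin{equation}\label{eq.taylor}
\begin{split}
\Phi_\eta(u+\varepsilon c)={}&\Phi_\eta(u)+2\varepsilon\re\la x-u,c\ra\\
&+\varepsilon^2\Bigl(\eta\Tr(AC^*BC)-\re\Tr(X^*CX^*C)-\|c\|_2^2\Bigr)+O(\varepsilon^3).
\end{split}
\end{equation}
Note that $\re\Tr(X^*CX^*C)=\re\la\Theta c,c\ra$.

Given $u$, choose a fresh circular letter $s$. Let $\cD$ be the span of the letters obtained by applying diagrams to tensors $LsR$, with $L$ and $R$ built from $u$. This space is invariant under $\Theta$ and $\Theta^\dagger$.

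\begin{lemma}\label{le.stable}
Suppose that $u$ maximizes $\Phi_\eta$, where $\eta\ge0$. Then
\begin{enumerate}
\item $x+x^\sharp=2u$;
\item $0\le\eta\Tr\bigl(A\,M(d)^*B\,M(d)\bigr)\le2\|d\|_2^2+2\re\la\Theta d,d\ra$ for all $d\in\cD$;
\item $\|X\|\le\sqrt2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the vanishing of the linear term in \eqref{eq.taylor} for all self-adjoint $c$.

For (2) take $c=d+d^\sharp$. Terms containing $s$ twice or $s^*$ twice vanish. By cyclicity, $\|c\|_2^2=2\|d\|_2^2$ and $\la\Theta c,c\ra=2\la\Theta d,d\ra$. The term $\eta\Tr(AC^*BC)$ is the sum of non-negative contributions from $d$ and $d^\sharp$. Now use that the quadratic term in \eqref{eq.taylor} is at most $0$.

For (3), consider the black matrix $\zeta=(X^*X)^m$, the red matrix $\zeta'=(XX^*)^m$, and the letter $c_{i\nu}=\zeta_{ik}s_{k\rho}\zeta'_{\rho\nu}$ in $\cD$. By \eqref{eq.free},
\[
\|c\|_2=\Tr\bigl((X^*X)^{2m}\bigr),\qquad\|\Theta c\|_2=\Tr\bigl((X^*X)^{2m+1}\bigr).
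\]
Moreover $\la\Theta c,c\ra=\la\Theta^2c,\Theta c\ra=0$, because the factors in \eqref{eq.free} then have an odd number of legs. Let $t$ be the letter with $M(t)=X\zeta^2=\zeta'^2X$. From \eqref{eq.free}, cyclicity and \eqref{eq.schur} we obtain
\begin{align*}
\la\Theta^2c,c\ra
&=\tau(\zeta^*_{j'k}\,x_{j\mu'}\,x_{i\mu}\,\zeta_{ik})\;\tau(\zeta'_{\rho\nu}\,x_{j\nu}\,x_{j'\mu}\,\zeta'^*_{\rho\mu'})\\
&=\tau(x_{j\mu'}t_{j'\mu})\;\tau(t_{j\mu'}x_{j'\mu})
=\delta^{-2}\la t,x^\sharp\ra^2 ,
\end{align*}
where the stars apply to individual entries. By (1), $\la t,x^\sharp\ra=\Tr((2U-X)^*X\zeta^2)$. This is the trace of a real function of $U^*U$, so $\la\Theta^2c,c\ra\ge0$.

Applying (2) to $d=c-\frac12\Theta c$ now gives
\[
0\le\|c\|_2^2-\tfrac14\|\Theta c\|_2^2-\tfrac12\la\Theta^2c,c\ra ,
\]
and hence $\Tr((X^*X)^{2m+1})\le2\Tr((X^*X)^{2m})$. Let $m\to\infty$.
\end{proof}

\begin{proposition}\label{pr.max}
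The functional $\Phi_0$ has a maximizer.
\end{proposition}
\begin{proof}
First let $\eta>0$. The functional $\Phi_\eta$ is bounded above, and its supremum is approached by diagram polynomials. We must make them bounded. Since $\|X\|\le\eta^{-1/2}$, the quadratic term in \eqref{eq.taylor} is at most $K_\eta\|c\|_2^2$ in absolute value, with $K_\eta$ independent of $u$. For $c=\frac12(x+x^\sharp)-u$, Taylor's theorem therefore gives
\[
\Phi_\eta(u+\varepsilon c)\ge\Phi_\eta(u)+(2\varepsilon-K_\eta\varepsilon^2)\|c\|_2^2 .
\]
Taking $\varepsilon$ small shows that $\|c\|_2\to0$ along a maximizing sequence. Taking $\varepsilon=1$ then shows that the letters $\frac12(x+x^\sharp)$ form another maximizing sequence. They are bounded and are norm limits of diagram polynomials, so they define a maximizer $u_\eta$.

Next we bound $u_\eta$ from below. For a real continuous function $g$, let $d\in\cD$ be given by $M(d)=g(UU^*)M(s)g(U^*U)$. By parity $\la\Theta d,d\ra=0$. So Lemma~\ref{le.stable}(2) and \eqref{eq.free} give
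\[
\eta\,\bigl(\Tr(A\,g(U^*U)^2)\bigr)^2\le2\,\bigl(\Tr g(U^*U)^2\bigr)^2 .
\]
Hence $(\lambda+\eta)^2\ge\eta/2$ for every $\lambda$ in the spectrum of $U^*U$. If $\eta\le1/8$, this implies $\lambda\ge\eta$. Lemma~\ref{le.stable}(3) then gives $\lambda\le2(\lambda+\eta)^2\le8\lambda^2$, so that $\lambda\ge1/8$.

By Lemma~\ref{le.stable}(3) and functional calculus, $x$ has representatives $p$ with $\|M(p)\|\le2$. By Lemma~\ref{le.stable}(1) their self-adjoint parts represent $u_\eta$, and these are bounded independently of $\eta$. For $\eta=1/m$ choose one of them, $p_m$, so that the first $m$ moments of $M(p_m)^*M(p_m)$ are within $1/m$ of those for $u_{1/m}$. Let $u$ be represented by $(p_m)$. The distribution of $U^*U$ is the limit of those for the $u_{1/m}$. Hence $U$ is invertible and $\Phi_0(u)=\lim_\omega\Phi_{1/m}(u_{1/m})$. Since $\Phi_0\le\Phi_\eta$, the letter $u$ maximizes $\Phi_0$.
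\end{proof}

From now on $u$ is a maximizer of $\Phi_0$, so that $X=(U^*)^{-1}$. Our goal is to prove that $x=u$. We first extract one more consequence of stability.

\begin{lemma}\label{le.nr}
We have $\nr(x_{++})\nr(x_{--})\le1$.
\end{lemma}
\begin{proof}
Write $N=\Gamma^\omega$. In terms of entries,
\begin{align*}
(\Theta c)_{e'f}&=\sum_{e,f'}\bigl(w(e)/w(f')\bigr)^{1/2}\,x_{ef}\,c_{\ol e\,\ol{f'}}\,x_{e'f'},\\
(\Theta^\dagger c)_{\ol e\,\ol{f'}}&=\sum_{e',f}\bigl(w(e')/w(f)\bigr)^{1/2}\,x_{ef}^*\,c_{e'f}\,x_{e'f'}^* .
\end{align*}
So we may view $\Theta$ and $\Theta^\dagger$ as $4\times4$ matrices over $N\otimes N^\op$. Let $W$ be a word in these two matrices. Applying $\varphi\otimes\varphi$ to $W$ replaces the words on the left and on the right of $c$ by their expectations. What remains is a combination of diagrams with one input and one output of each colour. It is therefore a scalar matrix $\lambda_W1$, and $\la Ws,s\ra=\lambda_W\|s\|_2^2$ by \eqref{eq.free}.

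Now let $\widetilde\Theta$ be the $4\times4$ matrix with entry $X_{fe}\otimes X_{f'e'}^\op$ in row $(e',f)$ and column $(\ol e,\ol{f'})$. Consider the operation that multiplies $L\otimes R^\op$ by $(\lambda/\lambda')^{1/4}$ whenever $L$ and $R$ have weights $\lambda$ and $\lambda'$. It is multiplicative and preserves $\varphi\otimes\varphi$. The formulas above show that it sends $\widetilde\Theta$ to $\Theta$ and $\widetilde\Theta^*$ to $\Theta^\dagger$. Consequently, for every polynomial $g$,
\[
(\mathrm{tr}_4\otimes\varphi\otimes\varphi)\bigl(g(\widetilde\Theta+\widetilde\Theta^*)\bigr)
=\la g(\Theta+\Theta^\dagger)s,s\ra/\|s\|_2^2 .
\]
By Lemma~\ref{le.stable}(2), the right-hand side is non-negative for $g(t)=(2+t)|g_1(t)|^2$ with $g_1$ a polynomial. The state on the left is faithful on the minimal tensor product, so $2+\widetilde\Theta+\widetilde\Theta^*\ge0$.

The diagonal entry of $\widetilde\Theta$ at $(-,+)$ is $x_{++}\otimes x_{--}^\op$. Thus $\re\bigl(\psi(x_{++})\psi'(x_{--})\bigr)\ge-1$ for all states $\psi,\psi'$ on $N$. Since $x_{++}$ has weight $q^2\ne1$, the modular group multiplies it by arbitrary phases. The lemma follows.
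\end{proof}

\subsection{Maximizers are connections}\label{ss.energy}

Put $z=x-u$. By Lemma~\ref{le.stable}(1) we have $z^\sharp=-z$. With
\[
a=u_{++},\qquad b=q^{-1/2}u_{+-},\qquad a'=z_{++},\qquad b'=q^{-1/2}z_{+-},
\]
the matrices $U=M(u)$ and $Z=M(z)$ take the form
\begin{equation}\label{eq.form}
U=\begin{pmatrix}a&b^*\\ qb&a^*\end{pmatrix},\qquad
Z=\begin{pmatrix}a'&-b'^*\\ qb'&-a'^*\end{pmatrix}.
\end{equation}
The next lemma is pure operator theory. Its hypothesis on $q$ is equivalent to $\delta\ge3$.

\begin{lemma}\label{le.energy}
Let $0<q\le(3-\sqrt5)/2$, and let $U,Z$ be matrices of the form \eqref{eq.form} whose entries are bounded operators on a Hilbert space. Put $X=U+Z$ and $S=a+a'$. Assume that
\[
X=(U^*)^{-1},\qquad\|X\|\le\sqrt2,\qquad\nr(S)\le1 .
\]
Let $\xi$ be a vector such that
\begin{equation}\label{eq.init}
\|a\xi\|^2=\|b\xi\|^2=\frac{\|\xi\|^2}{1+q^2},\qquad\|(b+b')\xi\|=\|S\xi\| ,
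\end{equation}
and put $\xi_k=S^k\xi$. Then
\begin{enumerate}
\item $\|\xi_{k+1}\|^2+q^2\|\xi_k\|^2\ge\|\xi\|^2/100$ for all $k$;
\item $y\xi_k\to0$ for every entry $y$ of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\|\xi\|=1$. In the real part of
\[
(U^*X)_{11}+q^2(U^*X)_{22}+q^2(XU^*)_{11}+(XU^*)_{22}=2(1+q^2)
\]
the terms involving $a'$ and $b'$ cancel. This leaves
\begin{equation}\label{eq.gauge}
a^*a+q^2(b^*b+bb^*+aa^*)=1+q^2 .
\end{equation}
Define $\eta_{k+1}$ by $X(\xi_k,0)=(\xi_{k+1},\eta_{k+1})$, so that $\eta_{k+1}=q(b+b')\xi_k$. Put $n_k=\|\xi_k\|^2$ and $\gamma_k=\|Z(\xi_k,0)\|$. The relation $U^*X=1$ gives
\begin{equation}\label{eq.back}
a^*\xi_k+qb^*\eta_k=\xi_{k-1},\qquad b\xi_k+a\eta_k=0\qquad(k\ge1).
\end{equation}
We will see that the $\gamma_k$ make $n_k$ grow, that the $\eta_k$ make it decay, and that the first effect is the stronger one. Fix $m\ge0$ and write
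\[
G^2=\sum_{k=0}^m\gamma_k^2,\qquad H^2=\sum_{k=1}^{m+1}\|\eta_k\|^2 .
\]

\emph{Step 1: bounding $H$ by $G$.} For $k\ge1$ let $\rho_k$ be the second component of
\[
X^*Z(\xi_{k-1},0)=X^*(\xi_k,\eta_k)-(\xi_{k-1},0).
\]
Then $\|\rho_k\|\le\sqrt2\,\gamma_{k-1}$. By \eqref{eq.back},
\[
\rho_k=(b-b')\xi_k+(a-a')\eta_k=-(b+b')\xi_k-S\eta_k ,
\]
and so $\eta_{k+1}=-qS\eta_k-q\rho_k$. We pair this with $\eta_{k+1}$ and sum over $1\le k\le m$. With $\eta(\lambda)=\sum_{k=1}^{m+1}\lambda^k\eta_k$ and normalized measure on the circle, we have
\[
\Bigl|\sum_{k=1}^m\la S\eta_k,\eta_{k+1}\ra\Bigr|
=\Bigl|\int_{|\lambda|=1}\lambda\la S\eta(\lambda),\eta(\lambda)\ra\Bigr|\le\nr(S)H^2\le H^2 .
\]
It follows that $(1-q)H^2\le\|\eta_1\|^2+\sqrt2\,qGH$, and therefore
\begin{equation}\label{eq.H}
H^2\le\frac{2q^2}{(1-q)^2}G^2+\frac2{1-q}\|\eta_1\|^2\le0.764\,G^2+3.24\,\|\eta_1\|^2 .
\end{equation}

\emph{Step 2: the energy balance.} Since $\la X(\xi_k,0),U(\xi_k,0)\ra=n_k$, we have
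\begin{equation}\label{eq.pol}
\gamma_k^2=n_{k+1}+\|\eta_{k+1}\|^2+\|U(\xi_k,0)\|^2-2n_k .
\end{equation}
For $k=0$, condition \eqref{eq.init} turns this into $n_1=1+\gamma_0^2-\|\eta_1\|^2$. For $k\ge1$, equations \eqref{eq.gauge} and \eqref{eq.back} give
\begin{align*}
\|U(\xi_k,0)\|^2&=(1+q^2)n_k-q^2\|b^*\xi_k\|^2-q^2\|a^*\xi_k\|^2,\\
\|a^*\xi_k\|^2&\ge n_{k-1}-2q\|b\xi_{k-1}\|\,\|\eta_k\| .
\end{align*}
Substituting in \eqref{eq.pol}, we find
\[
(n_{k+1}+q^2n_k)-(n_k+q^2n_{k-1})\ge\gamma_k^2+q^2\|b^*\xi_k\|^2-\|\eta_{k+1}\|^2-2q^3\|b\xi_{k-1}\|\,\|\eta_k\| .
\]
Here $\|b\xi_0\|\le1$. For $k\ge2$ we have $\|b\xi_{k-1}\|\le(1+q^2)^{1/2}\|\eta_{k-1}\|$, by \eqref{eq.back} and \eqref{eq.gauge}. Since $2q^3\le0.112$ and $2q^3(1+q^2)^{1/2}\le0.12$, summation yields
\[
n_{m+1}+q^2n_m\ge1+G^2+q^2\sum_{k=1}^m\|b^*\xi_k\|^2-1.12\,H^2-0.112\,\|\eta_1\| .
\]
By \eqref{eq.init} and $\|X\|^2\le2$, we have $\|\eta_1\|^2\le2q^2/(1+q^2)\le0.255$. Inserting this and \eqref{eq.H}, we conclude that
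\begin{equation}\label{eq.final}
n_{m+1}+q^2n_m\ge\frac1{100}+\frac{G^2}{10}+q^2\sum_{k=1}^m\|b^*\xi_k\|^2 .
\end{equation}
This proves (1).

\emph{Step 3: decay.} Berger's power inequality \cite{Pea} gives $\nr(S^k)\le1$, so $n_k\le4$. By \eqref{eq.final} and \eqref{eq.H}, the sequences $\gamma_k$, $b^*\xi_k$ and $\eta_k$ tend to $0$. In particular $Z(\xi_k,0)\to0$. Using \eqref{eq.back}, we also get
\begin{align*}
U(0,\xi_k)&=(b^*\xi_k,a^*\xi_k)=(0,\xi_{k-1})+o(1),\\
U^*(0,\xi_{k-1})&=(qb^*\xi_{k-1},a\xi_{k-1})=(0,\xi_k)+o(1).
\end{align*}
As $Z=X(1-U^*U)$, this shows that $Z(0,\xi_k)\to0$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.conn}]
Let $N=\Gamma^\omega$. We use Lemma~\ref{le.energy} in two situations.

In the \emph{left} one, $N$ acts by left multiplication on its completion for the norm $\varphi(y^*y)^{1/2}$. The matrices are those of \eqref{eq.form}, and $S=x_{++}$.

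In the \emph{right} one, $N^\op$ acts by right multiplication on the completion for the norm $\varphi(yy^*)^{1/2}$. We transpose the matrices and reverse the order of the rows and of the columns. This is a $*$-anti-isomorphism $M_2(N)\to M_2(N^\op)$ which just exchanges the diagonal entries. It preserves the form \eqref{eq.form}, the relation $X=(U^*)^{-1}$ and the norm of $X$. Now $S$ is right multiplication by $x_{--}$.

In both situations every $(0,0)$-tensor $\xi$ satisfies \eqref{eq.init}. Indeed, $XU^*=X^*U=1$ gives
\[
u_{i\mu}u_{i\mu}=\tfrac12(x_{i\mu}u_{i\mu}+x^*_{i\mu}u_{i\mu})=\delta ,
\]
so that $\|u\xi\|_2^2=\|\xi u\|_2^2=\delta\,\varphi(\xi^*\xi)$. It remains to apply \eqref{eq.entries} to the letters $u\xi,x\xi$ in the left situation and to $\xi u,\xi x$ in the right one.

By Lemma~\ref{le.nr}, the hypothesis $\nr(S)\le1$ holds in at least one situation. There Lemma~\ref{le.energy}(1), with $\xi=1$, shows that $S$ has spectral radius at least $1$. Hence $\nr(S)=1$, and Lemma~\ref{le.nr} gives the hypothesis in the other situation as well.

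Consider the $(0,0)$-tensor
\[
T=z^*_{i\mu}z_{i\mu}=\sum_{e,f}(w(e)w(f))^{-1/2}z_{ef}^*z_{ef},
\]
and put $y_k^\pm=T^{1/2}(x_{\pm\pm})^k$. Lemma~\ref{le.energy}(2), in the left situation with $\xi=1$, shows that
\[
m_k:=\varphi\bigl((y_k^+)^*y_k^+\bigr)\longrightarrow0 .
\]
The elements $y_k^\pm$ are entries of the Gaussian tensor $Y=T^{1/2}x^k$. On the paths $(-)^k(+)^k$ and $(+)^k(-)^k$, the only non-crossing pairing that does not vanish is the fully nested one. Let $\kappa$ be the coefficient in $E(Y^\sharp Y)$ of the pair of nested pairings. Then
\[
m_k=q^{-k}\kappa,\qquad\varphi\bigl((y_k^-)^*y_k^-\bigr)=q^k\kappa .
\]
Since $y_k^-$ has weight $q^{-2k}$, it follows that $\varphi(y_k^-(y_k^-)^*)=m_k$.

Lemma~\ref{le.energy}(1), in the right situation with $\xi=T^{1/2}$, now says that
\[
m_{k+1}+q^2m_k\ge\varphi(T)/100 .
\]
Therefore $\varphi(T)=0$ and $z=0$. So $U=X=(U^*)^{-1}$, and $u$ is a connection.
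\end{proof}

\subsection{On quantum automorphism groups and ergodic actions}

Theorem~\ref{th.main} used only graphs with two vertices. Other graphs give further results.

Let $D=\bigoplus_jM_{n_j}(\bC)$ carry a state $\psi$ with density matrices $\varrho_j$. Recall that $\psi$ is a \emph{$\delta$-form} if every $\varrho_j^{-1}$ has trace $\delta^2$, in which case $\delta^2\ge\dim D$. The quantum automorphism algebra $A_{\mathrm{aut}}(D,\psi)$ is universal for a unitary corepresentation on $L^2(D,\psi)$ that makes the unit and the multiplication of $D$ into intertwiners \cite{Ban02}.

\begin{proposition}
If $\psi$ is a $\delta$-form with $\delta\ge3$, then $L(A_{\mathrm{aut}}(D,\psi))$ is QWEP.
\end{proposition}
\begin{proof}
For both graphs take a root and one further vertex for each $j$. Join the root to the $j$th vertex by $n_j$ edges, weighted by the eigenvalues of $\delta\varrho_j$, and add their reverses. This is a $\delta$-graph. Normalized matrix units identify $L^2(D,\psi)$ with the span of the loops of length two at the root. The unit becomes $\delta^{-1/2}$ times the cup, and the multiplication becomes $\delta^{1/2}$ times the middle cap.

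For a Gaussian connection $u$, the block of $u^{(2)}$ at the roots thus defines a $*$-homomorphism $A_{\mathrm{aut}}(D,\psi)\to\Gamma^\omega$. The columns of $E(u^{(2k)})$ are combinations of non-crossing pairings, and these are fixed vectors \cite{Ban02}. We finish as in the proof of Theorem~\ref{th.main}.
\end{proof}

For the last result the two graphs are different.

\begin{theorem}\label{th.erg}
If the compact quantum group underlying $B_u(F)$ acts ergodically on a von Neumann algebra $N$, then $N$ is QWEP.
\end{theorem}
\begin{proof}
For $n=2$ the quantum group is coamenable, and $N$ is injective \cite{DLRZ}. Let $n\ge3$, let $\psi$ be the invariant state on $N$, and write $F\ol F=\epsilon$. The fixed vector $R$ of $v\otimes v$ can be normalized so that
\begin{equation}\label{eq.R}
R^*R=\delta,\qquad(R^*\otimes1)(1\otimes R)=\epsilon .
\end{equation}
The non-crossing pairings made from $R$ span the fixed vectors of all tensor powers of $v$.

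We recall the description of ergodic actions in \cite{DY1,DY2}. Take one black vertex $p$ for each irreducible equivariant Hilbert module $\mathcal E_p$ over the underlying $C^*$-algebra, with $o$ denoting the algebra itself. The black edges index a decomposition into irreducibles, given by equivariant unitaries
\[
\bigoplus_{e:\,p\to p'}\mathcal E_{p'}\longrightarrow\mathcal E_p\otimes\bC^n .
\]
These have entries $V_{fe}:\mathcal E_{p'}\to\mathcal E_p$, where $f$ runs over a basis of $\bC^n$. Multiplying entries along paths gives unitaries $V^{(k)}$. The entries of the $V^{(k)}$ indexed by loops at $o$ span a weakly dense $*$-subalgebra of $N$, on which the quantum group acts through the index $f$. Pulling $R$ back through $V^{(2)}$ gives a scalar cup at every black vertex, and these cups again satisfy \eqref{eq.R}.

Regard the indices $f$ as the edges of a red graph with one vertex. Replace both graphs by their bipartite double covers, and multiply the cups at odd vertices by $\epsilon$. This removes the sign from \eqref{eq.R}. By the singular value decomposition we can then choose the edges so that all cups have the form of \S\ref{ss.graphs}, which gives two $\delta$-graphs.

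At black and red vertices of the same parity, $V$ is unitary and intertwines the cups. Writing $V=M(t)$, we thus have $M(t)M(t^\sharp)^*=1$ and hence $t=t^\sharp$. So $t$ satisfies the relations of a connection at these vertices. From now on we use only loops based at the even lifts of $o$ and of the red vertex. The corresponding entries of the $t^{(2k)}$ span a weakly dense $*$-subalgebra of $N_0$, the fixed point algebra of the subgroup $\{\pm1\}$.

Let $u$ be a Gaussian connection on the same two graphs. On loops, let $P$ be either of the scalar matrices $(\id\otimes\psi)(t^{(2k)})$ and $E(u^{(2k)})$. Its range lies in the span of the red non-crossing pairings, by invariance of $\psi$ in the first case and by \eqref{eq.wick} in the second. By the intertwining property, $P^*$ sends each red pairing to the corresponding black one. These two conditions determine $P$, so the two matrices agree.

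Products and adjoints of loop entries are again multiples of loop entries, by the same rules for $t$ and for $u$. The two families therefore have the same $*$-distribution. Hence $N_0$ is isomorphic to a subalgebra of $\Gamma^\omega$ generated by homogeneous elements. It is QWEP by \S\ref{ss.qwep}, and so is $N$ by Lemma~\ref{le.Z2}.
\end{proof}

\end{document}
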